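# A construction of Chern–Simons–Dirac conformal field theories in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider $N$ flavours of Wilson fermions on the cubic lattice, coupled to a non-compact Maxwell–Chern–Simons field. For every sufficiently large Chern–Simons level we prove that there is a critical mass at which the conserved currents have a scaling limit. The limit satisfies the Osterwalder–Schrader axioms and is conformally invariant. For $N\geqslant2$ it violates parity at separated points, and therefore is not free. This gives a line of interacting, unitary, three-dimensional conformal field theories arising from a finite-range action. The proof is a block-spin renormalisation group in which the gauge field is replaced by the linking numbers of the fermion lines.

**Keywords:** conformal field theory, Chern–Simons theory, renormalisation group, Grassmann measures, Euclidean quantum field theory

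**A.M.S. subject classification:** 81T08, 81T16, 81T25, 81T40

# Table of contents

1. Introduction
2. Grassmann fields with Wilson lines
3. The renormalisation group map
4. Solution at the critical point

Appendix A. Proof of Lemma 3.1

# 1 Introduction

Let $M$ be an even integer and let $A$ be a real gauge field on the oriented links of $(\mathbb Z/M\mathbb Z)^3$, with field strength $F_p$ on the plaquette $p$. For a unit cube $c$, let $(\bar A_c)_\mu$ be the mean of $A$ over the four edges parallel to $e_\mu$, and let $(\bar F_c)_\mu$ be the mean of $F$ over the two faces orthogonal to $e_\mu$. For $\theta>0$ the Maxwell–Chern–Simons action of level $2\pi/\theta$ is

$$S_{\rm g}(A):=\frac1{2\theta}\Big(\sum_pF_p^2+i\sum_c\bar A_c\cdot\bar F_c\Big).$$

With $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ the Pauli matrices, the Wilson–Dirac operator is

$$(D_W(A)\psi)_x:=3\psi_x-\frac12\sum_{\mu,\pm}(1\mp\sigma_\mu)e^{iA(x,x\pm e_\mu)}\psi_{x\pm e_\mu}.$$

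We take $N$ flavours of Grassmann fields and probe their currents by vector fields $a=(a_1,\dots,a_N)$ on $\mathbb R^3$, which are periodised and integrated along the links. The partition function is

$$Z_M(a):=\lim_{\eta\downarrow0}\frac{\int e^{-S_{\rm g}(A)-\eta|A|^2}\prod_{i=1}^N\det\big(D_W(A+a_i)+m\big)\,\mathrm dA}{\int e^{-S_{\rm g}(A)-\eta|A|^2}\,\mathrm dA}.\tag{1.1}$$

Our aim is to construct the scaling limit of this model at its critical mass. The limit has the formal action

$$\int_{\mathbb R^3}\Big[\sum_i\bar\psi_i\,\sigma\cdot(\nabla+iA)\psi_i+\frac{i}{2\theta}A\cdot\operatorname{curl}A\Big]\mathrm dx .\tag{1.2}$$

The coupling $\theta$ is dimensionless and is expected not to run, so the theory is neither subcritical nor asymptotically free. It has long been predicted to define an interacting conformal field theory [SSW89, CFW93]. Whether a local model in three dimensions can have an interacting, unitary and conformal scaling limit is a basic question of constructive field theory, and we answer it with this example.

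## 1.1 Methodology and main results

The Chern–Simons weight is oscillatory, so positivity is of no use for estimates. It also destroys the determinant structure on which fermionic expansions rely. Our construction rests instead on three observations.

First, the integral over $A$ multiplies each configuration of fermion lines by a phase given by their linking numbers. This phase has no length scale, and we keep it exactly, with the same $\theta$, at every step of the renormalisation group. There is thus no beta function to control.

Second, if a line is moved across a surface, the phase changes by a local, purely imaginary pair interaction between lines. For small $\theta$ this interaction has a convergent Mayer expansion, even when the lines have activity of order one. We may therefore straighten the Wilson lines created by a block-spin transformation at a cost $O(\theta)$. After straightening, the usual power counting applies.

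Third, the lattice violates the conformal Ward identities by local insertions, which the same map transports to larger scales. Their growing components are excluded by lattice symmetries, with two exceptions. One renormalises the action of the conformal algebra on the source. The other is a mass term, which we show to vanish.

Set $a^\varepsilon(x):=\varepsilon a(\varepsilon x)$ and, for complex $a$ of class $C^2$,

$$|||a|||:=\sum_{x\in\mathbb Z^3}\ \sup_{|y-x|\leqslant1}\ \sum_{k\leqslant2}|\nabla^ka(y)| .$$

**Theorem 1.1.** *Let $N\geqslant1$. There exist $\theta_0,r_0>0$, a geometric sequence of even integers $M$, and a smooth function $m_c:[0,\theta_0]\to\mathbb R$ with $m_c(0)=0$, such that for $m=m_c(\theta)$ and $|||a|||<r_0$*

$$\lim_{\varepsilon\to0}\lim_{M\to\infty}\frac{Z_M(a^\varepsilon)}{Z_M(0)}=e^{W(a)} .$$

*The functional $W$ is bounded and analytic in $a$, and smooth in $\theta\in[0,\theta_0]$.*

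The Schwinger functions of the currents are $S_k:=\mathrm D^ke^{W}(0)$, and the truncated ones are $W_k:=\mathrm D^kW(0)$. We regard each $a_i$ as a one-form. We write $\mathsf L_v$ for the Lie derivative and $\iota$ for the map $x\mapsto-x$.

**Theorem 1.2.** *If $\theta_0$ is small enough, the following statements hold.*

1. *The $S_k$ satisfy the Osterwalder–Schrader axioms. They are symmetric, Euclidean covariant, reflection positive and clustering, and $|S_k(a^1,\dots,a^k)|\leqslant C^kk!\prod_l|||a^l|||$.*
2. *The currents are conserved and conformally covariant of dimension two. That is, $W$ is invariant under $a_i\mapsto a_i+\nabla\phi_i$, and $\mathrm DW(a)[\mathsf L_va]=0$ for every conformal Killing field $v$ and every Schwartz $a$ in its domain.*
3. *If $N\geqslant2$, there are test functions $a^1,\dots,a^4$ with disjoint compact supports and a constant $c\neq0$ such that*
$$W_4(a^1,\dots,a^4)-W_4(\iota^*a^1,\dots,\iota^*a^4)=c\,\theta+O(\theta^2).$$

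**Remark 1.3.** By reconstruction [OS75], the currents are Wightman fields in $2+1$ dimensions. Gaussian conformal currents, and currents bilinear in free massless scalars or spinors, have $\iota$-invariant correlations at separated points. Part 3 shows that for small $\theta>0$ our currents are not linear combinations of such fields. This is stronger than non-Gaussianity, which holds already for free fermionic currents.

**Remark 1.4.** We construct only the currents, and not the charged fields or a stress tensor. For $N=1$ we do not prove that the limit differs from a free theory. We make no claim that the expansion in $\theta$ converges.

## 1.2 Comparison with the literature

**Fermionic field theories.** Our starting point is the work of De Vecchi, Fresta and Gubinelli [DFG22]. They construct weakly coupled subcritical Grassmann measures by a forward-backward stochastic equation and leave the critical theories open. In two dimensions, the Gross–Neveu model is known from [GK85a, FMRS86] and the Thirring model from [BFM07]. Duch [Duc24] has since extended the flow equation and the stochastic coupling to the former; see also [ObS26]. We use a discrete renormalisation group rather than a stochastic equation, because it leaves finitely many generators in each block.

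**Three dimensions.** The ultraviolet limit of the massive Gross–Neveu model with many flavours was reported in [CFMS91]. Ultraviolet stability of the super-renormalisable $\mathrm{QED}_3$ is proved in [Dim20]. Massless Dirac fermions with a marginal gauge interaction were analysed order by order in [GMP10]. Non-Gaussian fixed points have been constructed for models with a non-local kinetic term [BMS03, GMR21, GMRS25], following the two-dimensional example [GK85b]. Cai and Ding [CD26] obtain conformally invariant limits for loop soup clusters, a percolation model attached to the free field. We know of no earlier construction of an interacting, reflection positive conformal field theory from a finite-range model in three dimensions.

**Chern–Simons matter.** Maxwell–Chern–Simons theory goes back to [DJT82]. Lattice versions and their relation to linking numbers are discussed in [FM89, XC24]. The perturbative non-renormalisation of the level is due to [CH85, SSW89], and our first observation is a non-perturbative counterpart of it. The theory (1.2) was proposed for the Mott transition of anyons in [CFW93]. Its non-abelian relatives are studied in [GMP+12, AGY12].

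**Tools.** We use the Gaussian block-spin transformation for fermions [BOS89, Wie93] and the tree formulas of [BK87, AR95, Les87]. Restoring space-time Ward identities on a lattice by tuning finitely many coefficients is an idea of [CCMP90]. That conformal invariance should follow from the absence of a vector operator of the appropriate dimension goes back to [Pol88]; see also [DTW16].

**Structure of the paper.** Section 2 introduces interactions with Wilson lines and the straightening operation. Section 3 defines the renormalisation group map and studies its linearisation. Section 4 tunes the mass and proves the two theorems. The estimates on the free kernels are in Appendix A.

# 2 Grassmann fields with Wilson lines

In this section we eliminate the gauge field and prove the two expansions used at each step. Identities between expectations are always meant on a torus. The maps that occur in them are given by series which also make sense on $\mathbb Z^3$. We estimate them there, and return to the torus in Section 4.2. We write $\langle x\rangle:=(1+|x|^2)^{1/2}$.

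## 2.1 Linking numbers

A *current* $J$ is a finite integer combination of oriented segments $[x,y]$, regarded as a vector-valued measure. We write $|J|$ for its total variation and $\langle a,J\rangle$ for the line integral of $a$. Note that $\operatorname{div}[x,y]=\delta_x-\delta_y$.

On the torus $\mathbb R^3/M\mathbb Z^3$, a current with $\operatorname{div}J=0$ and $\int J=0$ is the boundary of a surface, $J=\operatorname{curl}\Sigma$. For a smooth even function $\rho$ we set

$$\mathrm{Lk}_\rho(J):=\langle\Sigma,\rho*J\rangle .$$

This does not depend on the choice of $\Sigma$, since $\rho*J$ is a curl. The associated bilinear form is symmetric.

**Lemma 2.1.** *There are a positive definite convolution operator $g$ on links and a smooth real function $\rho$ with $\int\rho=1$, both exponentially decaying and invariant under all symmetries of the cube, with the following property. For every divergence-free lattice current $J$, the average of $e^{i\langle A,J\rangle}$ in (1.1) equals*

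$$e^{-\frac\theta2\langle J,gJ\rangle}\,w(J),\qquad w(J):=\mathbf 1_{\int J=0}\;e^{\frac{i\theta}2\mathrm{Lk}_\rho(J)} .\tag{2.1}$$

**Proof.** Take Fourier transforms with respect to the centres of links and plaquettes. Put $\hat p_\mu=2\sin(p_\mu/2)$, $\mathsf K=i\hat p\,\times$ and $\mathsf c=\prod_\mu\cos(p_\mu/2)$. The quadratic form $2\theta S_{\rm g}$ has symbol $\mathsf K^2+i\mathsf c\mathsf K$. As $\eta\downarrow0$, the zero mode produces the indicator function. On the other transverse modes $\mathsf K^2=\hat p^2$, and the inverse symbol is

$$\mathcal C=g-i\,\mathsf cg\,\mathsf K^{-1},\qquad g:=(\hat p^2+\mathsf c^2)^{-1}.\tag{2.2}$$

The function $g$ is positive and analytic. If $J$ bounds a lattice surface $\Sigma$, then $\langle J,\mathsf cg\mathsf K^{-1}J\rangle=\langle\Sigma,\mathsf cg\,J\rangle$.

Now $\mathsf cg$ is the Fourier transform of an exponentially decaying function $k$ on $(\mathbb Z+\frac12)^3$ with $\sum k=1$. Let $\phi$ be a smooth radial function of integral one supported in $\{|x|<\frac12\}$, and put $\rho:=\sum_yk(y)\phi(\cdot-y)$. Take a plaquette centred at $u$ and a link along its normal centred at $u'$. Their pairing through $\rho$ is the integral of $\rho$ over the unit cube centred at $u-u'$, which is $k(u-u')$. $\square$

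Formula (2.1) also defines the model at $\theta=0$. Shrinking all currents by a factor $L$ replaces $\rho$ by $\rho_L(x):=L^3\rho(Lx)$.

**Lemma 2.2.** *Let $J,J'$ be boundaries with $J-J'=\operatorname{curl}\Sigma$, and let $\mathsf b(x):=x\int_{1/L}^1t^{-4}\rho(x/t)\,\mathrm dt$. Then*

$$\mathrm{Lk}_{\rho_L}(J)=\mathrm{Lk}_\rho(J')+\langle\Sigma,\rho*(J+J')\rangle+\iint\mathsf b(x-y)\cdot\big(J(\mathrm dx)\times J(\mathrm dy)\big).\tag{2.3}$$

**Proof.** By bilinearity, the first two terms add up to $\mathrm{Lk}_\rho(J)$. Differentiating $t^{-3}\rho(x/t)$ in $t$ gives $\rho_L-\rho=\operatorname{div}\mathsf b$. Since $\operatorname{div}J=0$, we have $(\operatorname{div}\mathsf b)*J=\operatorname{curl}\int J(\mathrm dy)\times\mathsf b(\cdot-y)$. Pairing this with a surface bounded by $J$ gives the last term. $\square$

We fix $\kappa_0>0$ smaller than the decay rates of $\rho$ and $g$, and small enough for Lemma 3.1.

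## 2.2 Spaces of interactions

We adjoin to the Grassmann algebra commuting symbols $U^J$, where $J=(J^1,\dots,J^N)$ consists of one current per flavour, with $U^JU^{J'}=U^{J+J'}$. For a kernel $T$ we put $T_U(x,y):=T(x,y)U^{[x,y]}$, the segment carrying the flavour on which $T$ acts. On a torus we define

$$\omega_a(PU^J):=\Big(\int P\,\mathrm d\bar\psi\,\mathrm d\psi\Big)\,w\Big(\sum_iJ^i\Big)\,e^{i\sum_i\langle a_i,J^i\rangle}.$$

Let $\omega_a^{\rm bare}$ be the same functional with the additional factor in (2.1). Then $Z_M(a)=\omega^{\rm bare}_a(e^{-\bar\psi(D_W+m)_U\psi})$, where $D_W:=D_W(0)$.

**Definition 2.3.** *(Interaction). A frame $\tau$ consists of a root $x\in\mathbb Z^3$, a finite multiset of fields $\psi_{i,y},\bar\psi_{i,y}$, and currents $J^i$ obeying the Gauss law*

$$\operatorname{div}J^i=\sum_{\bar\psi_{i,y}\in\tau}\delta_y-\sum_{\psi_{i,y}\in\tau}\delta_y .$$

*Its degree is the number of its fields. Its size $s(\tau)$ is the larger of $\sum_i|J^i|$ and the greatest distance from the root to a field or to a point of a current. An interaction is a sum $V=\sum_\tau V_\tau U^{J_\tau}$, where $V_\tau$ is a Grassmann polynomial containing exactly the fields of $\tau$. We set*

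$$|V_x|:=\sum_{\tau\text{ rooted at }x}|V_\tau|\,h^{\deg\tau}e^{\kappa s(\tau)},\qquad\|V\|_{h,\kappa}:=\sup_x|V_x| .$$

*Here $|V_\tau|$ is the least $\ell^1$ norm of the coefficients in an expansion of $V_\tau$ into products of forms $u\cdot\psi_{i,y}$ and $u\cdot\bar\psi_{i,y}$, with $u\in\mathbb C^2$ of length one.*

By translation, each $V_x$ belongs to a fixed Banach space $\mathfrak B$. We identify $\mathfrak B$ with the translation invariant interactions. A term of $\bar\psi T_U\psi$ is rooted at each of its two ends with weight $\frac12$. On a torus, an interaction is a periodic family whose frames obey the Gauss law modulo the periods, and we sum over the roots in one period. We shall also allow a second species of fields on $L^{-1}\mathbb Z^3$, with its own weight in place of $h$.

The *flat part* of an interaction is obtained by setting $U=1$. For $V\in\mathfrak B$ we write $\hat V(p)$ for the symbol of its flat bilinear part, which is a $2\times2$ matrix for each flavour.

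Let $\mathfrak G$ be the group generated by the rotations of the cube, the permutations of flavours, and charge conjugation

$$\psi\mapsto\sigma_2\bar\psi^T,\qquad\bar\psi\mapsto-\psi^T\sigma_2,\qquad J\mapsto-J,\qquad a\mapsto-a .$$

A symbol $v_0(p)+\sigma\cdot v(p)$ is even under charge conjugation if $v_0$ is even and $v$ is odd in $p$. At $a=0$ there is also an antilinear symmetry. It combines $\iota$ with $\psi\mapsto\sigma_2\psi$, $\bar\psi\mapsto\bar\psi\sigma_2$, and it maps $m$ to $\bar m$. All the operations below commute with these symmetries.

**Definition 2.4.** *(Local map). A map $\Phi$ defined on a ball of bounded families indexed by $\mathbb Z^3$ is local if it is bounded and analytic and, for some $C,c>0$,*

$$|(\mathrm D\Phi\,O)_y|\leqslant C\sum_xe^{-c|y-x/L|}|O_x| .$$

*Here $L=1$ unless the map includes a rescaling. A vector field is regarded as the family of its restrictions to unit cubes, with the supremum norm.*

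Compositions of local maps are local. By Cauchy's estimate, on a smaller ball each higher derivative decays in any one of its arguments. Taking geometric means, it decays in all of them. When we call a local map smooth in $\theta$, we mean that its $\theta$-derivatives are local too.

## 2.3 Straightening and integration

**Definition 2.5.** *(Straightening). Let $R\in[2,\infty]$. Consider a frame of degree at most four and size at most $R$ which obeys the Gauss law in $\mathbb R^3$. Choose one of its fields uniformly at random. Replace $J$ by the current $J'$ which joins every field to the chosen one by a segment, oriented according to the Gauss law. Move the root to the integer point nearest to the chosen field. In degree zero, put $J'=0$ and keep the root. Leave all other frames unchanged. The average of this operation is the linear map $P_R$.*

The new frame has size at most $6s+1$. Moreover $J^i-J'^i=\operatorname{curl}\Sigma^i$, where $\Sigma^i$ is a cone with apex at the old root, and the total area of the cones is at most $4Rs$. In degrees two and four, $P_\infty V$ depends only on the flat part of $V$. Also,

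$$\|(P_R-P_\infty)V\|_{h,\kappa}\leqslant Ce^{-\kappa R}\|V\|_{h,10\kappa}.\tag{2.4}$$

We need three standard facts about trees.

**(T1)** [BK87, AR95]. Let $q$ be a symmetric $n\times n$ matrix. The connected part of $\exp(-\frac12\sum_{k,l}q_{kl})$ is

$$\sum_T\prod_{kl\in T}(-q_{kl})\int\mathrm dP_T(t)\,e^{-\frac12\sum_{k,l}t_{kl}q_{kl}} .$$

Here $T$ runs over the trees on $\{1,\dots,n\}$, and $P_T$ is a probability measure on positive semidefinite matrices with unit diagonal. If $\operatorname{Re}q$ is positive semidefinite, the exponential has modulus at most one.

**(T2)** [Les87, GMR21]. The truncated expectation of $n$ monomials in a Gaussian Grassmann field is a sum over sets of $n-1$ contractions which join the monomials into a tree. Each term is the product of these contractions and an averaged Gram determinant. For the identity covariance and unit vectors, the determinant has modulus at most one.

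**(T3)** Suppose that $u,\mathsf a,\gamma\geqslant0$, that $\gamma$ is symmetric, and that $\sum_{\tau'}\gamma(\tau,\tau')u(\tau')e^{\mathsf a(\tau')}\leqslant\mathsf a(\tau)$ for all $\tau$. Then

$$\sum_{n\geqslant1}\frac1{(n-1)!}\sum_{\tau_2,\dots,\tau_n}\sum_T\prod_{kl\in T}\gamma(\tau_k,\tau_l)\prod_{k\geqslant2}u(\tau_k)\leqslant e^{\mathsf a(\tau_1)} .$$

This follows by induction on the depth of the tree, as seen from $\tau_1$.

In the next proposition $\omega^{\rm in}_a$ is either $\omega_a$ with $\rho$ replaced by $\rho_L$, or $\omega_a^{\rm bare}$. In the second case $S$ is assumed to contain only lattice currents.

**Proposition 2.6.** *Fix $K,R<\infty$, $L$, $h$ and $\kappa'\leqslant\kappa_0/10$. For $\theta$ and $\|f\|_\infty$ small enough there is a local map $(S,f)\mapsto S'$, from $\{\|S\|_{h,10\kappa'}<K\}$ to the space with norm $\|\cdot\|_{h,\kappa'}$, such that*

$$\omega^{\rm in}_a(e^S)=\omega_a(e^{S'})\qquad\text{if }f=\operatorname{curl}a .$$

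*It is smooth in $\theta$. The map $S\mapsto S'-P_RS$ is local with constants $O(\theta+\|f\|_\infty)$. The same statements hold with $a$ in place of $f$ and with $\omega_0(e^{S'})$ on the right.*

In the second version we say that the source is *absorbed*.

**Proof.** Call a frame, together with a choice in Definition 2.5, a particle, and include the probability of the choice in $S_\tau$. Expand $e^S$ in particles $\tau_1,\dots,\tau_n$. A product contributes to the Berezin integral only if it contains every generator, and then its currents are divergence-free. Straightening does not change $\int J$.

By (2.3), we may therefore straighten all the particles if we multiply the product by

$$\prod_ke^{i\sum_i\langle f_i,\Sigma^i_{\tau_k}\rangle}\;\exp\Big(-\frac12\sum_{k,l}q(\tau_k,\tau_l)\Big).$$

Here, with currents and surfaces summed over flavours, $q$ is the symmetrisation of

$$-i\theta\Big[\langle\Sigma_\tau,\rho*(J_{\tau'}+J'_{\tau'})\rangle+\iint\mathsf b(x-y)\cdot\big(J_\tau(\mathrm dx)\times J_{\tau'}(\mathrm dy)\big)\Big].$$

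In the bare case $\mathsf b=0$, and we add $\theta\langle J_\tau,gJ_{\tau'}\rangle$. To absorb the source, replace $\langle f_i,\Sigma^i\rangle$ by $\langle a_i,J^i\rangle$. In all cases $\operatorname{Re}q$ is positive semidefinite. Define $S'$ as the sum of the connected parts, with the factor $1/n!$, and root each cluster at the new root of its first particle.

We now bound this sum. A particle, its new current and its cones lie in the ball of radius $s$ about its old root. Their total length and area is $O(Rs)$. Let $d_{kl}$ be the distance between two such balls. A cluster connected by a tree $T$ has size at most $6\sum s_k+\sum_Td_{kl}+1$. The union of its balls has diameter at most $2\sum s_k+\sum_Td_{kl}$. For small $f$, each one-particle factor is at most $e^{\kappa's}$.

Apply (T1), and then (T3) with

$$u=|S_\tau|h^{\deg}e^{8\kappa's},\qquad\gamma=|q|e^{2\kappa'd},\qquad\mathsf a=\kappa'(1+s).$$

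Since the kernels decay at rate $\kappa_0$, the sum in the hypothesis of (T3) is at most $C\theta R^2K\,s(\tau)$. Indeed, we integrate over the lines and cones of $\tau$, and the sum over the root of $\tau'$ costs a power of $1+s(\tau')$, which the remaining factor $e^{\kappa's(\tau')}$ absorbs. So the hypothesis holds for small $\theta$.

These weights pay for the norm of the cluster and leave a factor $e^{-\kappa'\mathrm{diam}/2}$. A derivative with respect to $S_x$ or $f_x$ singles out a particle near $x$, and we take it as $\tau_1$ in (T3). The leftover factor then proves locality. A $\theta$-derivative produces a polynomial in $n$ and $\sum s_k$, which is absorbed in the same way after decreasing the bound on $\theta$. At $\theta=0$, $f=0$ only $P_RS$ remains. $\square$

**Lemma 2.7.** *Let $I$ be an interaction in two species $\xi,\chi$, measured with weight $2$ for $\xi$, any weight for $\chi$, and rate $10\kappa'$. If its norm is small enough, then*

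$$\int e^{-\bar\xi\xi+I}\,\mathrm d\bar\xi\,\mathrm d\xi=e^{I'},$$

*and $I\mapsto I'$ is local, with rate $\kappa'$ in the target. The smallness condition and the constants depend only on $\kappa'$.*

**Proof.** Write $I'$ as the sum of the truncated expectations, with the factor $1/n!$, and root each at the root of its first frame. Contractions join fields at the same site, so the Gauss law is preserved. By (T2), the preceding estimate applies with $\gamma(\tau,\tau')$ the number of pairs of $\xi$-fields of $\tau$ and $\tau'$ at a common site, and with $\mathsf a=\frac12\deg_\xi$. The sum in (T3) is at most $C\|I\|\deg_\xi\tau$. $\square$

# 3 The renormalisation group map

In this section we combine these expansions with a Gaussian block-spin transformation. The parameters are chosen in the order

$$\kappa=10^{-4}\kappa_0,\qquad L,\qquad h,\qquad r,\qquad L_0,\qquad M_0,\qquad R,\qquad\theta_0 .$$

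Here $L$ and $L_0$ are large odd block sizes, $r$ is the radius of a ball of interactions, and $M_0$ is the side of the last torus.

## 3.1 The Gaussian step

Let $\beta(k):=\prod_\mu\big(2k_\mu^{-1}\sin(k_\mu/2)\big)^4$ and define the lattice operator $D$ by

$$D(k)^{-1}:=1+\sum_{K\in k+2\pi\mathbb Z^3}\beta(K)^2(i\sigma\cdot K)^{-1}.$$

Let $\pi_L$ be the fourfold convolution of the uniform distribution on $\{x\in\mathbb Z^3:|x|_\infty<L/2\}$. Put $(Q\psi)_y:=L\sum_x\pi_L(x-Ly)\psi_x$, so that $\|Q\|^2\leqslant1/L$. For $\mathcal D\in\{D,D_W\}$ set

$$\begin{gathered}B:=(1-QQ^*)^{-1},\qquad\mathcal A:=\mathcal D+Q^*BQ,\\H:=\mathcal A^{-1}Q^*B,\qquad\bar H:=BQ\mathcal A^{-1},\qquad\mathcal D':=B-BQH .\end{gathered}$$

Completing the square gives

$$\bar\psi\mathcal D\psi+(\bar\chi-\bar\psi Q^*)B(\chi-Q\psi)=(\bar\psi-\bar\chi\bar H)\mathcal A(\psi-H\chi)+\bar\chi\mathcal D'\chi .\tag{3.1}$$

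**Lemma 3.1.** *The symbol $D(k)=i\sigma\cdot k+O(k^2)$ is analytic. There are $\kappa_0,C>0$, independent of $L$, with the following properties.*

1. *The kernels of $X:=-\frac12\log\mathcal A$ and $Y:=\frac12\log B$ are $O_L(e^{-\kappa_0|x-x'|/L})$ and $O(e^{-\kappa_0|y-y'|})$, respectively.*
2. *We have $H(x,y)=L^{-1}\int_{[-\pi L,\pi L]^3}\mathsf h(K)e^{iK\cdot(x/L-y)}\frac{\mathrm dK}{(2\pi)^3}$. The function $\mathsf h$ is analytic and bounded by $C\prod_\mu\langle K_\mu\rangle^{-4}$ for $|\operatorname{Im}K|\leqslant\kappa_0$, and $\mathsf h(2\pi l)=\delta_{l,0}$. In particular,*
$$|H(x,y)|+L\,|H(x+e_\mu,y)-H(x,y)|\leqslant CL^{-1}e^{-\kappa_0|x/L-y|}.\tag{3.2}$$
*The same holds for $\bar H$, with a function $\bar{\mathsf h}$.*
3. *We have $D'=D$. As $L\to\infty$, $D_W'\to D$ uniformly for $|\operatorname{Im}k|\leqslant\kappa_0$.*

The proof is in Appendix A.

## 3.2 Definition of the map

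Let $V$ be an interaction, measured in $\|\cdot\|:=\|\cdot\|_{h,\kappa}$. We transform $\omega_a(e^{-\bar\psi D_U\psi+V})$ by four operations.

*Substitution.* Insert $\int e^{-\bar\varphi\varphi}\mathrm d\bar\varphi\,\mathrm d\varphi=1$, where $\varphi$ lives on $L\mathbb Z^3$. Shrink space by the factor $L$ and move every root to the nearest integer point. Then substitute

$$\psi=H_U\chi+e^{X_U}\xi,\qquad\varphi=e^{Y_U}(\chi-Q_U\psi),$$

$$\bar\psi=\bar\chi\bar H_U+\bar\xi e^{X_U},\qquad\bar\varphi=(\bar\chi-\bar\psi Q^*_U)e^{Y_U},$$

keeping the root of each term. The Jacobian is $\exp(-2\operatorname{Tr}X_U-2\operatorname{Tr}Y_U)$. Diagonal matrix elements carry no current, so on $\mathbb Z^3$ it contributes only constants.

Measure the result with weight $2h$ for $\chi$, weight $2$ for $\xi$, and rate $1000\kappa$. By Lemma 3.1, each $\psi$ is replaced by a linear form of norm at most $Ch/L+C_L$. This is at most $h$ if $L$ and then $h$ are large. A frame of size $s$ acquires size at most $s/L+1$ plus the lengths of the added lines. Hence, for $L\geqslant2000$, the contribution of $V$ has norm at most $C\|V\|$. The Gaussian terms have finite norm, and by (3.1) their flat part is $-\bar\xi\xi-\bar\chi D\chi$.

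*Straightening.* Apply Proposition 2.6 with $\kappa'=100\kappa$. Apart from the Jacobian constants, the result is $-\bar\xi\xi-\bar\chi D_U\chi+I$. By (2.4),

$$\|I\|\leqslant C\|V\|+C_{L,h}e^{-\kappa R}+C_{L,h,R}\,(\theta+\|f\|_\infty).$$

*Integration.* Apply Lemma 2.7 to $I$, with $\kappa'=10\kappa$.

*Normalisation.* Average the symbol of $I'_y$ over the flavours, and let $t_{\mu\nu}$ be its Taylor coefficient of $i\sigma_\mu p_\nu$. For $z=z_0+\sigma\cdot\vec z$ put $\tilde z:=z_0-\sigma\cdot\vec z$. Then

$$\tilde z\,\sigma\cdot p+\sigma\cdot p\,z=2z_0\,\sigma\cdot p+2i\,\sigma\cdot(p\times\vec z).$$

Let $z_y$ be the unique matrix for which this expression reproduces the trace and the antisymmetric part of $t$. Substitute $\chi_y\mapsto e^{z_y}\chi_y$ and $\bar\chi_y\mapsto\bar\chi_ye^{\tilde z_y}$. Since $|z_y|\leqslant Ch^{-2}|I'_y|$, this is a local operation with values in the space with norm $\|\cdot\|_{h,\kappa}$.

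Finally, collect the constants rooted at $y$, including the Jacobians, into $E_y$, and rename $\chi$ as $\psi$. This defines $V'=\mathcal R(V,f)$ and $E(V,f)$. We have proved the following.

**Proposition 3.2.** *The maps $\mathcal R$ and $E$ are local on $\{\|V\|<r,\ \|f\|_\infty<\theta_0\}$ and smooth in $\theta\in[0,\theta_0]$. They are covariant under the symmetries and under translations by $L\mathbb Z^3$. With $f=\operatorname{curl}a$ and $a'(y)=La(Ly)$,*

$$\omega_a(e^{-\bar\psi D_U\psi+V})=e^{\sum_yE_y}\,\omega_{a'}(e^{-\bar\psi D_U\psi+V'}).\tag{3.3}$$

*There is a version which absorbs a small source, with $a'=0$. Let $\mathcal R^0$ be the map with $\theta=0$, $f=0$ and $R=\infty$. Then $\mathcal R^0(0)=0$, and $V\mapsto\mathcal R(V,f)-\mathcal R^0(V)$ is local with constants $O(e^{-\kappa R})+O_R(\theta+\|f\|_\infty)$.*

The lattice model is brought to this form by two *initial steps*. The first is Proposition 2.6 in the bare case, which turns $\omega^{\rm bare}_a$ into $\omega_a$. The second consists of the four operations above with $\mathcal D=D_W$ and block size $L_0$. Its input must be measured with a weight that is large depending on $L_0$. The first step provides this when $\theta$ and $m$ are small.

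In the second step $I$ contains the additional term $\bar\chi(D-D_W')_U\chi$, which is small for large $L_0$ by Lemma 3.1. The output $V_0=V_0(\theta,m)$ at $a=0$ is therefore as small as we wish.

## 3.3 Linearisation

Let $\mathcal SV$ be obtained from $V$ by shrinking space, substituting $\psi=H_U\chi$ and $\bar\psi=\bar\chi\bar H_U$, applying $P_\infty$ and dropping constants. Let $\mathcal L$ be $\mathcal S$ followed by the linearised normalisation. This operator preserves the degree, so its bounds do not depend on $h$. The remaining terms of $\mathrm D\mathcal R^0(0)$ involve at least two fields $\xi$, each of relative weight $C_L/h$. Thus

$$\mathrm D\mathcal R^0(0)=\mathcal L+O_L(h^{-2})\tag{3.4}$$

in the sense of local maps.

We let $\mathcal L$ act on the $\mathfrak G$-equivariant linear maps from a finite-dimensional representation into $\mathfrak B$. The *scalar*, *vector* and *tensor* sectors correspond to $\mathbb C$, $\mathbb C^3$ and the traceless symmetric matrices. On these, charge conjugation and flavour permutations act trivially. A sector is *odd* if charge conjugation acts by $-1$.

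**Lemma 3.3.** *There is a constant $C$, independent of $L$, such that $|(\mathcal LO)_y|\leqslant CL^{-2}\sum_xe^{-\kappa|y-x/L|}|O_x|$. Moreover:*

1. *In the scalar sector, $L$ is a simple eigenvalue and the rest of the spectrum lies in $|\lambda|\leqslant C/L$.*
2. *The spectral radius is at most $C/L^2$ in the vector sector, and at most $C$ in the tensor sector.*
3. *In an odd sector, $\mathcal L$ multiplies $\hat V(0)$ by $L$, and has norm at most $C$ on $\{\hat V(0)=0\}$.*

**Proof.** By (3.2), each field gains a factor $C/L$, and terms of degree zero are annihilated. This proves the first bound. On translation invariant interactions the sum over $x$ costs $L^3$. Thus the norm of $\mathcal L$ is $O(L^{-1})$ in degree four and $O(L^{-3})$ in higher degrees.

In degree two, $\mathcal SV$ has straight lines and symbol

$$L\sum_K\bar{\mathsf h}(K)\hat V(K/L)\mathsf h(K),$$

where $K$ runs over $k+2\pi\mathbb Z^3$ modulo $2\pi L$. Its value at $k=0$ is $L\hat V(0)$, and the normalisation does not change this value. Suppose that $\hat V$ vanishes to order $\ell\leqslant3$ at the origin. Then $|\hat V(K/L)|\leqslant C(|K|/L)^\ell\|V\|$ in the strip, and Lemma 3.1 gives

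$$\|\mathcal LV\|\leqslant CL^{1-\ell}\|V\| .\tag{3.5}$$

With $\ell=1$ this proves Part 3. It also covers the tensor sector, where $\hat V(0)=0$ by symmetry.

In the scalar sector $\hat V=\mu+it\,\sigma\cdot p+O(p^2)$. The operator $\mathcal L$ maps into $\{t=0\}$ and multiplies $\mu$ by $L$. On $\{\mu=t=0\}$ we use (3.5) with $\ell=2$. This proves Part 1.

In the vector sector $\hat V(0)=0$, and the linear Taylor coefficient is antisymmetric, so the normalisation removes it. By charge conjugation, the quadratic Taylor term is a multiple of the identity matrix, with a symmetric two-tensor as coefficient. Symmetric two-tensors do not contain the vector representation of the rotations of the cube. Hence (3.5) applies with $\ell=3$ on the range of $\mathcal L$.

It remains to gain another factor $1/L$ in degree four. Move all fields to the root. The resulting polynomial is a combination of $(\bar\psi_i\psi_i)^2$ and of

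$$(\bar\psi_i\sigma_\alpha\psi_i)(\bar\psi_k\sigma_{\alpha'}\psi_k),\qquad i\neq k,\quad0\leqslant\alpha,\alpha'\leqslant3,\quad\sigma_0=1 .$$

Flavour symmetry makes the coefficients symmetric in $\alpha,\alpha'$. Charge conjugation excludes the terms in which exactly one index is zero. Only scalars and symmetric two-tensors are left, so the polynomial vanishes in the vector sector. The error made by moving the fields contains a difference of $H$ or $\bar H$, and (3.2) provides the extra factor. $\square$

Combining the lemma with (3.4) and Proposition 3.2, we choose the parameters so that throughout the domain

$$|(\mathrm D_V\mathcal R\,O)_y|\leqslant CL^{-2}\sum_x\langle y-x/L\rangle^{-10}|O_x|,\tag{3.6}$$

with $C$ independent of $L$. We can also make $\mathrm D_V\mathcal R(V,0)$ as close to $\mathcal L$ as we wish, for $V\in\mathfrak B$ with $\|V\|<r$. We take $L$ so large that the $L$-independent constants arising from (3.6) and Lemma 3.3 are less than $\frac12L^{1/8}$.

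**Remark 3.4.** At $\theta=0$, each step preserves interactions of degree at most two. On their flat parts it acts as the exact Gaussian transformation (3.1) of $\mathcal D-\hat V$, followed by the normalisation. If $\hat V(0)=0$, constant fields with $\chi=L\psi$ are null vectors of this quadratic form. So the new symbol also vanishes at $p=0$. If in addition $V$ is $\mathfrak G$-invariant, the derivative of the step multiplies $\hat O(0)$ by $Le^{2z_0}$, for every $O\in\mathfrak B$ of degree at most two.

# 4 Solution at the critical point

In Section 4.1 we tune the mass, and in Section 4.2 we remove the cutoffs. Section 4.3 proves conformal invariance, and Section 4.4 proves reflection positivity and parity violation. Throughout, $\vartheta:=L^{-1/2}$.

## 4.1 The critical trajectory

**Proposition 4.1.** *There is a smooth real function $m_c$, with $m_c(0)=0$, such that the trajectory $V_{j+1}=\mathcal R(V_j,0)$ starting from $V_0(\theta,m_c(\theta))$ stays in the ball of radius $r/4$. It converges to a fixed point $V_*$, with $\|\partial_\theta^k(V_j-V_*)\|\leqslant C_k\vartheta^j$. Moreover $V_*\to0$ as $\theta\to0$ and then $R\to\infty$.*

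We use the following form of the stable manifold theorem, here and in Section 4.3.

**Lemma 4.2.** *Let $\Lambda$ be a bounded operator whose spectrum avoids the circle $|\lambda|=\vartheta$. Consider the recursion $x_{j+1}=\Lambda x_j+g_j(x_j)$, where $g_j(0)=O(\vartheta^j)$ and the $g_j$ have uniformly small Lipschitz constants. The initial data for which $x_j=O(\vartheta^j)$ form a graph over the inner spectral subspace. The graph and the solutions are as smooth in parameters as the $g_j$.*

**Proof.** Such solutions are the fixed points of

$$x_j=\Lambda^jx_0^{\rm in}+\sum_{k<j}\Lambda^{j-1-k}g_k(x_k)^{\rm in}-\sum_{k\geqslant j}\Lambda^{j-1-k}g_k(x_k)^{\rm out}.$$

This is a contraction in the norm $\sup_j\vartheta^{-j}\|x_j\|$. For small data it suffices that the $g_j$ be defined on a ball. $\square$

**Proof of Proposition 4.1.** Work in the scalar sector. Since $1-\mathcal L$ is invertible, $\mathcal R$ has a unique small fixed point $V_*$, of size $O(e^{-\kappa R})+O_R(\theta)$. Lemmas 3.3 and 4.2 give a stable manifold of codimension one, smooth in $\theta$.

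Let $\theta=m=0$. By Remark 3.4, the trajectory stays among the interactions of degree at most two with $\hat V(0)=0$. There the spectral radius of $\mathcal L$ is at most $C/L$, so $V_0(0,0)$ lies on the stable manifold. The same remark shows that $\partial_m\hat V_j(0)$ grows with $j$. Hence the curve $m\mapsto V_0(0,m)$ is transversal to the manifold.

The implicit function theorem yields a unique small complex $m_c(\theta)$. It is real by the antilinear symmetry. $\square$

From now on $m=m_c(\theta)$, and $\mathcal L_j:=\mathrm D_V\mathcal R(V_j,0)$.

## 4.2 Removal of the cutoffs

We first take $\varepsilon=L_0^{-1}L^{-n}$. The spacing of the $j$-th lattice is then $\varepsilon_j:=L^{j-n}$. With $f=\operatorname{curl}a$, the field strength on that lattice is $f_j(x):=\varepsilon_j^2f(\varepsilon_jx)$.

We carry the source along for $j<n$ and absorb it at the step $j=n$. Accordingly, $f_n$ will stand for $a$, and $f_j:=0$ for $j>n$. Let $V_j^a$ be the resulting trajectory and put $\delta_j:=V_j^a-V_j$. Define

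$$W^{(n)}(a):=\sum_jW^{(n,j)}(a),\qquad W^{(n,j)}(a):=\sum_y\big[E_y(V_j^a,f_j)-E_y(V_j,0)\big].$$

The constants produced by the initial steps are included in the term $j=0$.

**Proposition 4.3.** *On a ball $|||a|||<r_1$, the functionals $W^{(n)}$ are analytic and converge uniformly as $n\to\infty$. Their $\theta$-derivatives of every order are bounded uniformly in $n$.*

**Proof.** Put $\bar\varepsilon_j:=\min(\varepsilon_j,1)$ and

$$\|\delta\|_j:=\sup_x|\delta_x|+\bar\varepsilon_j^{\,3}\sum_x|\delta_x| .$$

By (3.6),

$$\|\mathrm D_V\mathcal R\,\delta\|_{j+1}\leqslant\begin{cases}L^{9/8}\|\delta\|_j,&j<n,\\L^{-15/8}\|\delta\|_j,&j\geqslant n.\end{cases}\tag{4.1}$$

The first bound holds for every $j$ in the supremum norm alone. Both remain true if the weight $\langle\bar\varepsilon_jx\rangle^2$ is inserted in the norm. Since $\|f_j\|_j\leqslant C\varepsilon_j^2|||a|||$ for $j\leqslant n$, and $L^{9/8}<L^2$, induction gives

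$$\|\delta_j\|_j\leqslant C\,|||a|||\,\min(\varepsilon_j^2,\varepsilon_j^{-15/8}).\tag{4.2}$$

In particular the trajectory stays in the domain, and $|W^{(n,j)}|\leqslant C\varepsilon_j^{-15/8}$ for $j\geqslant n$.

For $j<n$ we obtain only $|W^{(n,j)}(a)|\leqslant C|||a|||/\varepsilon_j$. However, this bound holds on the larger ball $|||a|||\leqslant c\,\varepsilon_j^{-2}$, because no later step is involved. The function $W^{(n,j)}$ vanishes at $a=0$ and is even by charge conjugation. The Schwarz lemma therefore gives

$$|W^{(n,j)}(a)|\leqslant C\varepsilon_j\,|||a|||^2,\qquad j<n .\tag{4.3}$$

Thus the series converges uniformly in $n$.

Now compare the trajectories for $n$ and $n'>n$ at equal spacings. The deviations $\delta$ differ initially by $O(\varepsilon_0^2)$, and the backgrounds differ by $O(\vartheta^j)$. Their difference $\Delta_j$ satisfies

$$\|\Delta_{j+1}\|_{j+1}\leqslant L^{9/8}\|\Delta_j\|_j+C\vartheta^j\varepsilon_j^2 .$$

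Since $\vartheta L^2>L^{9/8}$, we get $\|\Delta_j\|_j\leqslant C\vartheta^j\varepsilon_j^2$. So each term with $j-n$ fixed is uniformly Cauchy as $n\to\infty$.

Finally, the $\theta$-derivatives of $\delta_j$ obey the linearised recursion, forced by terms bounded by $f_j$ and by lower derivatives of $\delta_j$. They satisfy (4.2), up to a power of $j-n$ when $j>n$. The argument for (4.3) is unchanged. $\square$

**Proposition 4.4.** *For fixed $n$ and $|||a|||<r_1$, we have $Z_M(a^\varepsilon)/Z_M(0)\to e^{W^{(n)}(a)}$ along $M=M_0L_0L^{\ell}$, $\ell\to\infty$. The $\theta$-derivatives converge too.*

**Proof.** On a torus we use the same series, with the pair function and the covariance of $\xi$ periodised. Each edge of a tree selects a relative position of two frames in $\mathbb R^3$, so clusters are again frames. There are three new features:

- a cluster can interact with its periodic images;
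- the Jacobian contains straight lines that wind around the torus;
- some frames obey the Gauss law only modulo the periods, and are not straightened.

Each feature involves a distance comparable to the side of the torus, and each of our estimates has room in its exponential weight. Let $M_j=M_0L^{\ell-j}$ be the side at step $j$. The map and its derivative then differ from those on $\mathbb Z^3$ by $O(e^{-cM_{j+1}})$. The derivative along frames of the third kind is of the same order. For small $\theta$ the constants depend only on $L$ and $h$.

Take $M_0$ even and large. Then (3.6) holds on every torus that occurs. The trajectory without source differs from $V_j$ by $O(e^{-cM_j})$, and (4.2) remains valid. Iterating (3.3),

$$\frac{Z_M(a^\varepsilon)}{Z_M(0)}=\exp\Big(\sum_{j<\ell}W_M^{(n,j)}(a)\Big)\frac{\mathcal Z(a)}{\mathcal Z(0)},\tag{4.4}$$

where $\mathcal Z$ is the partition function on the torus of side $M_0$. The sum tends to $W^{(n)}(a)$ by dominated convergence. By (4.2), $\mathcal Z(a)-\mathcal Z(0)\to0$. It remains to bound $|\mathcal Z(0)|$ from below.

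Consider first $\theta=0$ and $R=\infty$, and start $k$ steps before the end with $V=0$. The only terms produced are the winding lines of the Jacobians. The sum of their coefficients is $O(M_0^3e^{-cM_0})$. Writing $\mathbf 1_{\int J=0}$ as the average of $e^{i\alpha\cdot\int J}$ over $\alpha\in[0,2\pi]^3$, we find

$$\mathcal Z(0)=\int e^{O(M_0^3e^{-cM_0})}\prod_p\det D(p+\alpha)^N\frac{\mathrm d\alpha}{(2\pi)^3}.$$

Since $\det D>0$ away from the origin, the real part has a positive lower bound depending on $M_0$ but not on $k$.

The true interaction $k$ steps before the end is $V_{\ell-k}+O(e^{-cM_0L^k})$. By (4.1), the effect of the error on the last torus is $O(L^{9k/8}e^{-cM_0L^k})$. Fix $k$ so that this is negligible. Now $V_{\ell-k}\to V_*$ as $\ell\to\infty$. As $\theta\to0$ and then $R\to\infty$, we have $V_*\to0$, and the last $k$ maps converge. The lower bound therefore persists for large $R$ and small $\theta$.

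All the bounds hold for $\theta$-derivatives too, so these converge. $\square$

Let $W:=\lim_nW^{(n)}$. By Proposition 4.4, it inherits gauge invariance and invariance under a dense set of translations. By continuity it is invariant under all translations. Moreover,

$$W\big(a+a'(\cdot-y)\big)\to W(a)+W(a')\qquad\text{as }|y|\to\infty .\tag{4.5}$$

Indeed, each $W^{(n,j)}$ is asymptotically additive by locality, and our limits are uniform on a translation invariant ball.

**Remark 4.5.** At $\theta=0$, all steps remain exact if $\mathbf 1_{\int J=0}$ is replaced by $e^{i\alpha\cdot\int J}$, because they do not change $\int J$ except by rescaling. Only $\mathcal Z$ depends on $\alpha$. Choose $\alpha$ to give antiperiodic boundary conditions, for which the lower bound on $\mathcal Z(0)$ is proved as above. It follows that at $\theta=0$ we are computing the free theory with the infinite-volume propagator

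$$D_W^{-1}(x)=\frac{\sigma\cdot x}{4\pi|x|^3}+O(|x|^{-3}).\tag{4.6}$$

Its differences of order $k$ are $O(|x|^{-2-k})$.

## 4.3 Conformal invariance

In this section $a$ is a small Schwartz function, and constants may depend on it. Then (4.2) holds with the weight $\langle\bar\varepsilon_jx\rangle^2$.

An *insertion* is a family $O=(O_x)$ of perturbations of the bare action, possibly depending on $a$. Let $O_j^a$ be its image under the derivative of the steps leading to $V_j^a$. Put $O_j:=O_j^0$ and $P_j:=O_j^a-O_j$. The *response* of the insertion is $\langle\!\langle O\rangle\!\rangle:=\sum_jG_j$, where

$$G_j:=\sum_y\big[\mathrm D_VE(V_j^a,f_j)O_j^a-\mathrm D_VE(V_j,0)O_j\big]_y .$$

For summable $O$, the proof of Proposition 4.4 identifies the response with the infinite-volume expectation of $O$ with source $a$, minus the same quantity at $a=0$. We have

$$P_{j+1}=\mathrm D_V\mathcal R(V_j^a,f_j)P_j+\big[\mathrm D_V\mathcal R(V_j^a,f_j)-\mathcal L_j\big]O_j .\tag{4.7}$$

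Together with (4.1) and (4.2), this controls growing insertions at large scales:

$$\|P_n\|_n\leqslant K,\quad|O_{j,x}|\leqslant K\varepsilon_j^{5/4}\langle x\rangle^2\ \ (j\geqslant n)\quad\Longrightarrow\quad|G_j|\leqslant CK\varepsilon_j^{-5/8}\ \ (j\geqslant n).\tag{4.8}$$

Let $\nabla^U$ be the covariant symmetric difference and let $D_m:=(D_W+m)_U$. For a vector field $v$ put

$$\mathcal N[v]:=\sum_{x,i}\varepsilon^{-1}v(\varepsilon x)\cdot\big[(\nabla^U\bar\psi_i)_x(D_m\psi_i)_x+(\bar\psi_iD_m)_x(\nabla^U\psi_i)_x\big].$$

Each summand has zero expectation, by Berezin integration by parts. Hence

$$\langle\!\langle\mathcal N[v]\rangle\!\rangle=0\qquad\text{for compactly supported }v.\tag{4.9}$$

Let $\mathcal J[b]$ be the variation of the bare action under the shift $a\mapsto a+b$. When $b$ is linear in $a$, its response is $\mathrm DW^{(n)}(a)[b]$. Finally, put $\mathcal M[\phi]:=\sum_{x,i}\phi(\varepsilon x)\bar\psi_{i,x}\psi_{i,x}$.

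**Proposition 4.6.** *There are a number $c_*(\theta)$ and an $N\times N$ matrix $\zeta(\theta)$ commuting with permutations, both continuous in $\theta$, with $\zeta(0)=1$ and the following property. For every conformal Killing field $v$, the response of*

$$O:=\mathcal N[v]+c_*\,\mathcal M[\operatorname{div}v]-\mathcal J[\zeta f\times v]$$

*tends to zero as $n\to\infty$.*

**Proof.** Put $v_j(x):=\varepsilon_j^{-1}v(\varepsilon_jx)$.

*Step 1: the insertion without source.* By linearity and translation covariance,

$$O_{j,x}=T_j^0v_j(x)+T^1_j\nabla v_j(x)+T^2_j\nabla^2v_j(x),$$

with equivariant maps $T^k_j$ into $\mathfrak B$ which do not depend on $n$. For a conformal Killing field, $v$ and $\nabla^2v$ are vectors, and $\nabla v$ is the sum of a scalar and a vector. Since $v_j(x)=Lv_{j+1}(x/L)$, Taylor's formula and locality give linear recursions

$$\begin{aligned}T^0_{j+1}&=L\,\mathcal L_jT^0_j,\\T^1_{j+1}&=\mathcal L_jT^1_j+O(T^0_j),\\T^2_{j+1}&=L^{-1}\mathcal L_jT^2_j+O(T_j^0,T^1_j).\end{aligned}\tag{4.10}$$

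By Lemma 3.3, the diagonal operators are close to operators with spectrum in $|\lambda|\leqslant C/L$. The only exception is the eigenvalue $L$ in the scalar part of $T^1$. The mass insertion is transversal to the stable subspace there, as we saw in Proposition 4.1. By Lemma 4.2, there is a unique $c_*$ for which $T^k_j=O(\vartheta^j)$ for $k=0,1,2$.

*Step 2: the insertion with source, for $j\leqslant n$.* Freezing $f_j$ at the output point makes an error $O(\varepsilon_j^3)$ at each step. By (4.1),

$$\delta_{j,x}=\Phi_jf_j(x)+O(\varepsilon_j^3)$$

in the weighted norm. Here $\Phi_{j+1}=L^{-2}(\mathcal L_j\Phi_j+\mathrm D_f\mathcal R(V_j,0))$, acting on constant fields, is a bounded sequence of equivariant maps.

Insert this and Step 1 into (4.7). Among the terms linear in $a$, let $K_j$ be the coefficient of $v_j\otimes f_j$ without derivatives. It belongs to an odd sector and satisfies

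$$K_{j+1}=L^{-1}\mathcal L_jK_j+O(T^0_j).$$

By Lemma 3.3, the outer spectral subspace is parametrised by $\hat K(0)$. By equivariance, $\hat K(0)$ has the form $\sigma\cdot(\zeta'f\times v)$, with $\zeta'$ commuting with permutations. The insertions $\mathcal J[\zeta f\times v]$ realise all these values. By Remark 3.4 they are transversal to the stable subspace at $\theta=0$, and hence for small $\theta$. Lemma 4.2 gives a unique $\zeta(\theta)$ with $K_j=O(\vartheta^j)$.

We compute $\zeta(0)$. For constant $v$, in lattice units, $\mathcal N[v]=\bar\psi[D_m,v\cdot\nabla^U]\psi$. Its flat part vanishes, so the first initial step annihilates it when $f=0$. Thus $T_j^0=0$ for all $j$. For constant $f$, straightening the path with steps $u,u'$ gives the phase $e^{if\cdot(u\times u')/2}$. The first moments of the kernels of $D_W$ and $v\cdot\nabla$ are $\sigma$ and $v$. So, to first order in $f$, the commutator has the value

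$$if\cdot(\sigma\times v)=-i\sigma\cdot(f\times v)$$

at $p=0$. This is also the value for $\mathcal J[f\times v]$. By Remark 3.4, $\zeta(0)=1$.

Every other term in (4.7) has one more derivative or one more power of $f_j$, and carries a factor $\vartheta^j$. Hence the remainder $e_j:=P_j-K_j(v_j\otimes f_j)$ satisfies

$$\|e_{j+1}\|_{j+1}\leqslant L^{9/8}\|e_j\|_j+C\vartheta^j\varepsilon_j^2,\qquad\|e_0\|_0\leqslant C\varepsilon_0^2 .$$

Now replace $a$ by $ta$, with $|t|\leqslant c\,\varepsilon_j^{-2}$. The forcing at a step $k\leqslant j$ becomes $C\vartheta^k(|t|\varepsilon_k^2+|t|^2\varepsilon_k^3)$. Both terms grow in $k$ faster than $L^{9k/8}$. Therefore

$$\|P_j\|_j\leqslant C\vartheta^j|t|\,\varepsilon_j .\tag{4.11}$$

*Step 3: the response.* For $j\geqslant n$ we have $|O_{j,x}|\leqslant C\vartheta^n\varepsilon_j^{1/2}\langle x\rangle^2$. By (4.8) and (4.11), these scales contribute $O(\vartheta^n)$.

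For $j<n$, (4.11) gives $|G_j(ta)|\leqslant C\vartheta^j|t|\varepsilon_j^{-2}$. This function of $t$ is even and vanishes at zero. By Cauchy's estimate on $|t|\leqslant c\,\varepsilon_j^{-2}$, we get $|G_j(a)|\leqslant C\vartheta^j$. We also find that $G_j(a)$ equals its quadratic Taylor term up to $O(\varepsilon_j^4)$.

By dominated convergence, it suffices to show that this quadratic term tends to zero for fixed $j$. It is the sum over $y$ of a local trilinear expression in $v_j,f_j,f_j$. Freezing the three arguments at $y$ changes the sum by $O(\varepsilon_j)$, and leaves a $\mathfrak G$-invariant trilinear form. Rotation invariance forces this form to be $\sum_{i,k}c_{ik}\,v\cdot(f_i\times f_k)$. Permutation invariance makes $c_{ik}$ symmetric, so the form vanishes. $\square$

**Lemma 4.7.** *For small $\theta$ we have $c_*=0$, and $\langle\!\langle\mathcal N[v]\rangle\!\rangle=0$ for every conformal Killing field $v$.*

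**Proof.** *Affine fields.* Fix $n$ and let $v^\Lambda:=v\,\phi(\cdot/\Lambda)$, where $\phi$ is a smooth cutoff equal to one near the origin. Consider the insertion $\mathcal N[v^\Lambda]$. The gradient of $v_j^\Lambda$ is bounded uniformly in $j$ and $\Lambda$. Hence (4.1) gives

$$O_{j,x}=T_j^0v_j^\Lambda(x)+O(L^{9j/8}).$$

So (4.8) holds with $K$ independent of $\Lambda$. Each $G_j$ converges as $\Lambda\to\infty$, by locality. Therefore (4.9) extends to $v$.

*The constant $c_*$.* Take $v(x)=x$ in Proposition 4.6. The response of $\mathcal N[v]$ vanishes, and that of $\mathcal J[\zeta f\times v]$ is bounded. Hence $c_*\langle\!\langle\mathcal M[1]\rangle\!\rangle$ is bounded in $n$. We show that $\langle\!\langle\mathcal M[1]\rangle\!\rangle$ is unbounded for some $a$.

Let $\lambda$ be the eigenvalue near $L$ of $\mathrm D_V\mathcal R(V_*,0)$ in the scalar sector. Let $\mu_j\in\mathfrak B$ be the trajectory of $\mathcal M[1]$. Since $\mathcal L_j$ converges at rate $\vartheta^j$, the sequence $\lambda^{-j}\mu_j$ converges geometrically, uniformly in $\theta$.

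Apply the proof of Proposition 4.3 to the insertion $\lambda^{-n}\mathcal M[1]$. Its size is $O(\varepsilon_j^{7/8})$ for $j\leqslant n$, so the Schwarz lemma gives $G_j=O(\varepsilon_j^{15/8})$. For $j\geqslant n$ we use (4.8). As in that proof, the terms with $j-n$ fixed converge. Thus $\lambda^{-n}\langle\!\langle\mathcal M[1]\rangle\!\rangle$ converges uniformly in $\theta$, and the limit is continuous in $\theta$.

At $\theta=0$ the flat bilinear part of $V_*$ vanishes, because $D'=D$. Hence $\lambda=L$ by Remark 3.4. By Remark 4.5, the limit is then a non-zero multiple of the mass derivative of the free continuum functional. The mass derivative of the continuum propagator is $(4\pi|x|)^{-1}$. So, at separated points, the quadratic part of the limit has a kernel proportional to

$$|x|^{-4}\operatorname{tr}\big(\sigma_\mu\,\sigma\cdot x\,\sigma_\nu-\sigma_\mu\sigma_\nu\,\sigma\cdot x\big)=-4i\,\epsilon_{\mu\nu\rho}x_\rho|x|^{-4}\neq0 .$$

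The limit is therefore non-zero for some $a$ and all small $\theta$. Since $\lambda>1$, we conclude that $c_*=0$.

*Quadratic fields.* Fix $n$ again. Extend $T^1_j$ to all matrices by the recursion (4.10). Since $c_*=0$, its scalar and vector parts are $O(\vartheta^j)$. By Lemma 3.3, its tensor part is $O(L^{j/8})$. Also $|\nabla^2v_j^\Lambda|\leqslant C\varepsilon_j$ uniformly in $\Lambda$. It follows that

$$O_{j,x}=T_j^0v_j^\Lambda(x)+T^1_j\nabla v_j^\Lambda(x)+O\big((1+j)L^{9j/8}\big).$$

Again (4.8) applies uniformly in $\Lambda$, and (4.9) extends to $v$. $\square$

**Proof of Part 2 of Theorem 1.2.** Proposition 4.6 and Lemma 4.7 give $\mathrm DW(a)[\zeta f\times v]=0$. Since $\mathsf L_va=f\times v+\nabla(v\cdot a)$, gauge invariance turns this into

$$\mathrm DW(a)[\zeta_+\mathsf L_va_++\zeta_-\mathsf L_va_-]=0 .\tag{4.12}$$

Here $a_+$ is the flavour average of $a$, $a_-=a-a_+$, and $\zeta_\pm$ are the two eigenvalues of $\zeta$. Both are close to one. If they are equal, or if $N=1$, we are done.

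Otherwise, take $v$ constant and combine (4.12) with translation invariance. This shows that $W$ is invariant under translations of $a_-$ alone. By (4.5), $W(a)=W(a_+)+W(a_-)$. Applying (4.12) to $a_+$ and to $a_-$ separately gives the claim. It extends from small $a$ to the whole ball by analyticity. $\square$

**Proof of Theorem 1.1.** For $\varepsilon=L_0^{-1}L^{-n}$ the theorem follows from Propositions 4.1, 4.3 and 4.4. A general $\varepsilon$ equals $tL_0^{-1}L^{-n}$ with $t\in[1,L)$. Choose $r_0$ so small that $|||a^t|||<r_1$ for all such $t$. The infinite-volume limit is then $\exp W^{(n)}(a^t)$. The convergence in $n$ is uniform in $t$, and $W(a^t)=W(a)$ by dilation invariance. $\square$

## 4.4 Reflection positivity and parity violation

**Proof of Part 1 of Theorem 1.2.** The bound on $S_k$ is Cauchy's estimate, and symmetry is automatic. Euclidean covariance is contained in Part 2. Clustering follows from (4.5).

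Let $\mathsf r$ be the reflection $x_3\mapsto-x_3$ of the torus. Split $A$ into its part $A_0$ in the two fixed planes and its parts $A_\pm$ in the two halves. The Maxwell term is even under $\mathsf r$, the Chern–Simons term is odd, and every cube lies in one half. Hence

$$e^{-S_{\rm g}(A)-\eta|A|^2}=w_0(A_0)\,w_+(A_0,A_+)\,\overline{w_+(A_0,\mathsf r^*A_-)},\qquad w_0>0 .$$

By (2.1), adding a flat connection to $A$ does not change $Z_M$. So we may take the fermions antiperiodic in $x_3$. Site-reflection positivity of Wilson fermions [Lüs77, MP87] states that, for suitable functions $\Psi_k$,

$$\det(D_W(A)+m)=\sum_k\Psi_k(A_0,A_+)\overline{\Psi_k(A_0,\mathsf r^*A_-)} .$$

Its proof does not depend on the dimension. It requires anticommuting Hermitian Dirac matrices, the projections $(1\pm\sigma_3)/2$ in the hopping term, and positivity of the spin-independent part of $D_W+m$ within a plane. Here that part is at least $1+m>0$.

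It follows that $(a',a)\mapsto Z_M(\mathsf r^*a'+a)$ is a positive semidefinite kernel on real sources supported in the upper half. In particular $Z_M(0)>0$, since it is non-zero. Positivity passes to $e^{W(\mathsf r^*a'+a)}$. Differentiating at the origin gives reflection positivity of the $S_k$. $\square$

For the last part, let $W^0$ be the functional of one flavour at $\theta=0$, and let $\Xi:=\operatorname{curl}\,(-\Delta)^{-1/2}$.

**Lemma 4.8.** *Let $N\geqslant2$. Let $a$ be a source for the first flavour, and $b$ a source for the second with $\hat b\in C_c^\infty(\mathbb R^3\setminus\{0\})$. There are constants $c_1\neq0$ and $c_2$ such that*

$$\partial_\theta\,\mathrm DW(a)[b]\big|_{\theta=0}=\mathrm DW^0(a)[c_1\Xi b+c_2b].\tag{4.13}$$

**Proof.** Fix a small $\varepsilon$ and work on the torus. Let $Z_\alpha(a)$ be the partition function of one free flavour with the constant connection $\alpha$, and let $\partial$ be the gradient in the link variables. At $\theta=0$, $Z_M$ is the average over $\alpha$ of $\prod_iZ_\alpha(a_i)$.

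By Lemma 2.1, the $\theta$-derivative acts on this product as $\frac12\langle\partial,\mathcal C\partial\rangle+m_c'(0)\partial_m$. Here $\partial$ acts on all flavours, and $\mathcal C$ is (2.2), set to zero on constants.

The lattice source $b^\varepsilon$ has mean zero. So, by translation invariance, a term linear in $b$ vanishes unless $\mathcal C$ joins the second flavour to another one. That flavour must be the first, because $\partial Z_\alpha(0)$ is constant. Therefore

$$\partial_\theta\partial_b\log Z_M\big|_{\theta=0}=\frac{\int\langle\partial Z_\alpha(a),\mathcal C\,\partial\partial_bZ_\alpha(0)\rangle Z_\alpha(0)^{N-2}\,\mathrm d\alpha}{\int Z_\alpha(a)Z_\alpha(0)^{N-1}\,\mathrm d\alpha}.\tag{4.14}$$

Apply (4.4) and Remark 4.5 to $Z_\alpha$, and omit the normalising factor, which does not depend on $\alpha$ or $a$. A bounded variation of the link variables is an insertion of size $O(L^{9j/8})$. So (4.8) bounds the contribution of each scale to the gradient in $\ell^1$. The same bound applies to $\partial\mathcal Z_\alpha(a)-\partial\mathcal Z_\alpha(0)$. At $a=0$ the gradients of the $E_y$ vanish by charge conjugation, so $\partial\mathcal Z_\alpha(0)$ is constant.

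Hence, modulo constants and uniformly in $\alpha$ and $a$,

$$\partial Z_\alpha(a)=\mathcal Z_\alpha(0)\,\partial e^{W^{0,(n)}(a)}+o(1)\quad\text{in }\ell^1,\qquad M\to\infty .$$

The kernel of $\mathcal C$ is bounded and converges pointwise. The average of $\mathcal Z_\alpha(0)^N$ is bounded away from zero, as in Proposition 4.4. So (4.14) tends to $\langle\partial W^{0,(n)}(a),\mathcal C\,\Pi\,b^\varepsilon\rangle$, where $\Pi$ is the Hessian of the free lattice functional.

Now let $n\to\infty$. Away from the origin, the kernel of $\Pi$ is a product of two propagators (4.6). Thus $|\nabla^k\hat\Pi(p)|\leqslant C_k|p|^{1-k}$ for $k\geqslant2$. By Theorem 1.1, $\varepsilon^{-1}\hat\Pi(\varepsilon p)$ converges as a distribution on $\{p\neq0\}$, and so it converges there locally in $C^\infty$.

By Part 2 of Theorem 1.2, the limit is transverse, rotation covariant and homogeneous of degree one. On transverse fields it is therefore $c_1'|p|+c_2'\,ip\times$. We have $c_1'\neq0$, because the free two-point function does not vanish at separated points. Finally, $\varepsilon\,\mathcal C(\varepsilon p)\to-i(ip\times)^{-1}$. Multiplying the two symbols and using Proposition 4.3 and gauge invariance gives (4.13). $\square$

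**Proof of Part 3 of Theorem 1.2.** Let $a^1,a^2,a^3$ be sources for the first flavour with disjoint compact supports. Put $j:=W^0_4(a^1,a^2,a^3,\cdot)$. By (4.6) and dominated convergence, $j$ is given by the continuum fermion loop with four vertices. The terms with two sources on the same link are $O(\varepsilon)$.

Thus $j$ is the integral, against the three sources, of a function $j_{\mathbf x}(y)$, where $\mathbf x$ denotes three distinct points with vector indices. This function has singularities of order $|y-x_k|^{-2}$ and decays like $|y|^{-4}$. So it belongs to $L^{5/4}$, and depends continuously on $\mathbf x$ in that space. It is divergence-free by gauge invariance.

We check that $j_{\mathbf x}$ is not identically zero. Put the four points at $0,1,2,3$ on a coordinate axis, with all indices along that axis. The three cyclic orders, up to reversal, contribute a common non-zero factor times

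$$-\frac19+\frac1{16}+\frac1{144}=-\frac1{24}.$$

The operator $\Xi$ is bounded on $L^{5/4}$, and $\Xi^2j_{\mathbf x}=j_{\mathbf x}$. Hence $\Xi j_{\mathbf x}$ is a non-zero function. Choose a test function $a^4$, supported away from the three points, with $\langle\Xi j_{\mathbf x},a^4\rangle\neq0$. If $a^1,a^2,a^3$ are concentrated near these points, the four supports are disjoint and $\langle\Xi j,a^4\rangle\neq0$.

Let the fourth source have the second flavour. By Lemma 4.8, the distribution

$$\partial_\theta W_4(a^1,a^2,a^3,\cdot)\big|_{\theta=0}-c_1\Xi j-c_2j$$

has Fourier transform supported at the origin, so it is a polynomial. Its translates tend weakly to zero, by (4.5) and the uniform bound on the second $\theta$-derivative. Hence it vanishes.

The free loop is invariant under $\iota$, while $\Xi$ anticommutes with $\iota^*$. Therefore

$$W_4(a^1,\dots,a^4)-W_4(\iota^*a^1,\dots,\iota^*a^4)=2c_1\langle\Xi j,a^4\rangle\,\theta+O(\theta^2).\qquad\square$$

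# Appendix A  Proof of Lemma 3.1

Near $k=0$ we have $D(k)^{-1}=\beta(k)^2(i\sigma\cdot k)^{-1}+G(k)$ with $G$ analytic. Hence

$$D=(\beta^2+i\sigma\cdot k\,G)^{-1}\,i\sigma\cdot k$$

is analytic there and equals $i\sigma\cdot k+O(k^2)$. At other real points, $D^{-1}$ is the identity plus an anti-Hermitian matrix. So both choices of $\mathcal D$ are analytic and of the form $d_0+i\sigma\cdot d$, with $d$ real, $d_0\geqslant0$ and $d_0+|d|\geqslant c|p|$ on $[-\pi,\pi]^3$.

*A resolvent bound.* The Fourier transform of $\pi_L$ is $\hat\pi_L(p)=\beta(Lp)/\beta(p)$. Fix a coarse momentum $k\in[-\pi,\pi]^3$. Then $L^{1/2}Q$ maps the amplitudes $u_l$ at $p_l=(k+2\pi l)/L$ to $\sum_l\hat\pi_L(p_l)u_l$. We have $\hat\pi_L(p_0)\geqslant c$, $\sum_l\hat\pi_L(p_l)^2\leqslant1$, and $|p_l|\geqslant\pi/L$ for $l\neq0$. Therefore

$$\|u\|\leqslant C\big(L^{1/2}\|Qu\|+L\,\||p|u\|\big).$$

Let $t\geqslant0$ and $u'=(\mathcal A+t)u$. Since $1\leqslant B\leqslant2$, taking the real part of $\langle u,u'\rangle$ gives

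$$\|Qu\|^2+t\|u\|^2\leqslant\|u\|\|u'\| .$$

The equation itself gives $c\,\||p|u\|\leqslant\|u'\|+2L^{-1/2}\|Qu\|$. Combining the three inequalities,

$$\|(\mathcal A+t)^{-1}\|\leqslant\frac{C}{t+L^{-1}}.\tag{A.1}$$

Conjugate by $e^{\eta\cdot x/L}$ on the fine lattice and by $e^{\eta\cdot y}$ on the coarse one. This changes $\mathcal D$ by $O(|\eta|/L)$ and $Q$ by $O(|\eta|L^{-1/2})$, hence $\mathcal A$ by $O(|\eta|/L)$. So (A.1) persists for $|\eta|\leqslant2\kappa_0$, with $\kappa_0$ independent of $L$.

*Part 1.* The bound on $X$ follows from the conjugated resolvent bound and

$$\log\mathcal A=\int_0^\infty\big[(1+t)^{-1}-(\mathcal A+t)^{-1}\big]\mathrm dt .$$

The bound on $Y$ follows from the power series in $QQ^*$.

*Part 2.* The conjugated operators $H$ and $\mathcal D'$ have norms $O(L^{1/2})$ and $O(1)$. Hence $\mathsf h$ and the symbol of $\mathcal D'$ are analytic and uniformly bounded in the strip. The identity $\mathcal DH=Q^*\mathcal D'$ reads

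$$L\,\mathcal D(K/L)\,\mathsf h(K)=\hat\pi_L(K/L)\,\mathcal D'(K).$$

For $|\operatorname{Re}K|_\infty\geqslant\pi$, the inverse of $L\mathcal D(K/L)$ is uniformly bounded if $\kappa_0$ is small. Also $|\hat\pi_L(K/L)|\leqslant C\prod_\mu\langle K_\mu\rangle^{-4}$. This gives the decay of $\mathsf h$, and shifting the contour gives (3.2).

A constant $\psi$ satisfies $\mathcal A\psi=Q^*B(L\psi)$. So $H$ maps a constant $\chi$ to $\chi/L$, which means that $\mathsf h(2\pi l)=\delta_{l,0}$. The statements for $\bar H=\sigma_2H^T\sigma_2$ follow by transposition.

*Part 3.* For $k\neq0$, inverting the Schur complement gives

$$(\mathcal D')^{-1}=B^{-1}+Q\mathcal D^{-1}Q^*=1+Q(\mathcal D^{-1}-1)Q^* .$$

The symbol of the last term is $L^{-1}\sum_l\hat\pi_L(p_l)^2(\mathcal D(p_l)^{-1}-1)$. For $\mathcal D=D$, the identity $\hat\pi_L(p)\beta(p)=\beta(Lp)$ shows that it equals $D(k)^{-1}-1$. For $\mathcal D=D_W$, it converges to $D(k)^{-1}-1$ for real $k\neq0$, by dominated convergence. Since $D_W'$ is uniformly bounded for $|\operatorname{Im}k|\leqslant2\kappa_0$, Vitali's theorem completes the proof. $\square$
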